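# A polynomial Margulis lemma for closed hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $cn^{-11}$ is a Margulis number for every closed hyperbolic $n$-manifold, where $c>0$ is an absolute constant. The previous lower bounds decay exponentially in $n$. Following Douglas and Nowak, we use the Hellinger distance to turn small displacement into a quantitative form of amenability. We then rule this out by an arithmetic argument with polynomial constants. The same method answers, for neat groups, Breuillard's question whether the height gap in $\mathrm{GL}_d$ is polynomial in $d$.

## 1. Introduction

Throughout, $c$ and $C$ denote positive absolute constants, which may change from line to line.

For a discrete group $\Gamma<\operatorname{Isom}(\mathbb H^n)$, let $\Gamma_\varepsilon(x)$ be the subgroup generated by the elements that move $x$ by at most $\varepsilon$. Call $\varepsilon$ a *Margulis number* for $\mathbb H^n/\Gamma$ if $\Gamma_\varepsilon(x)$ is virtually abelian for every $x$. By the Margulis lemma, some $\varepsilon>0$ depending only on $n$ works for all $\Gamma$.

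### Previous results

For arbitrary discrete groups, the argument in [BGS] gives a Margulis number $e^{-O(n^2)}$. For manifolds, the best bound I know is due to Kellerhals [Ke], and it decays exponentially.

The same is true of the known lower bounds for the radius of the largest embedded ball in a closed hyperbolic $n$-manifold:

- $4^{-n-3}$, by Buser and Karcher [BK];
- $0.0025/17^{\lfloor n/2\rfloor}$, by Martin [Ma] and Friedland–Hersonsky [FH];
- $1/((n+3)\pi^{n-1})$ in the orientable case, by Kellerhals [Ke].

For cusped manifolds, Gendulphe [Ge] found a radius bound independent of $n$.

In the other direction, Kapovich constructed discrete free groups without parabolics whose Margulis numbers are at most $C/\sqrt n$; see [Be, §5]. In that ICM survey, Belolipetsky poses the problem of improving the lower bound and suggests that a polynomial one should exist.

### New results

**Theorem A.** *Let $n\ge2$, let $\Gamma<\operatorname{Isom}(\mathbb H^n)$ be discrete, and let $\varepsilon\le cn^{-11}$. If a loxodromic element $a\in\Gamma$ moves $x$ by at most $\varepsilon$, then $\Gamma_\varepsilon(x)$ preserves the axis of $a$. In particular, it is virtually cyclic.*

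**Corollary B.**

1. *Every complete hyperbolic $n$-manifold without parabolics, in particular every closed one, has $cn^{-11}$ as a Margulis number.*
2. *Every closed hyperbolic $n$-manifold contains an embedded ball of radius $cn^{-11}$, and has volume at least $(cn^{-23/2})^n$.*
3. *A cusped hyperbolic $n$-manifold of finite volume has $c\min(n^{-11},1/m)$ as a Margulis number, where $m$ is the largest order of an element in the holonomy group of a cusp. In particular, $e^{-C\sqrt{n\log n}}$ is a Margulis number for every hyperbolic $n$-manifold of finite volume.*

So the optimal constant for manifolds without parabolics lies between $cn^{-11}$ and $Cn^{-1/2}$.

Breuillard [Br1] proved that a finite set $S\subset\mathrm{GL}_d(\overline{\mathbb Q})$ generating a group that is not virtually solvable has normalized height $\hat h(S)\ge\epsilon_d>0$. The definition is recalled in §3. He asked whether $\epsilon_d$ can be taken polynomial in $1/d$; see the last section of [CHL]. The explicit estimates discussed there use almost laws of doubly exponential length.

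A linear group is *neat* if the eigenvalues of each of its elements generate a torsion-free subgroup of $\mathbb C^\times$. It is *strongly irreducible* if all its finite-index subgroups are irreducible.

**Theorem C.** *Let $S\subset\mathrm{GL}_d(\overline{\mathbb Q})$ be finite and symmetric. Then $\hat h(S)\ge cd^{-12}$ in each of the following cases:*

1. *$\langle S\rangle$ is strongly irreducible, and some element of $S$ has two eigenvalues whose ratio is not a root of unity;*
2. *$\langle S\rangle$ is neat and not solvable.*

For a finite symmetric set $S$ generating a group $\Gamma$, put
$$\delta(S)=\inf_\nu\ \max_{s\in S}\ \sup_{A\subset\Gamma}|\nu(sA)-\nu(A)|,$$
where $\nu$ ranges over probability measures on $\Gamma$. This vanishes exactly when $\Gamma$ is amenable. Pushing measures forward shows that $\delta$ does not increase under homomorphisms. Breuillard [Br2] bounded it below, for non-amenable subgroups of $\mathrm{GL}_d$, by a positive function of $d$.

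**Theorem D.** *Let $S\subset\mathrm{GL}_d(\mathbb C)$ be finite and symmetric, and suppose $\Gamma=\langle S\rangle$ is neat.*

1. *If $\Gamma$ is not solvable, then $\delta(S)\ge cd^{-18}$.*
2. *If $\Gamma$ is discrete and every $s\in S$ has Euclidean operator norm at most $1+cd^{-20}$, then $\Gamma$ is nilpotent.*

**What is not proved.** I do not obtain a polynomial Margulis number for all orbifolds or all cusped manifolds. The remaining case is that of a point where every element of small displacement is elliptic or parabolic. Breuillard's question is likewise answered only under the hypotheses of Theorem C. The exponents are not optimized.

### Method

Douglas and Nowak [DN] showed that, for an amenable action, the Hellinger distance between a probability measure and its translates is bounded below by the spectral gap of the group. We apply this principle to the proper action on $\mathbb H^n$. It shows that displacement $\varepsilon$ forces $\delta(S)\le\sqrt n\,\varepsilon$ (§2). In §4 we show that small $\delta(S)$ forces small height. In §3 we show that the height cannot be small.

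The use of eigenvalues of small height comes from [Br1]. Applying the product formula to a quantity that is small on the unitary group is the strategy of [CHL]. The new point is to use a commutator of two spectral projections in place of a group word. For orthogonal projections this commutator has norm at most $1/2$ in every dimension, so no pigeonhole argument in a compact group is needed.

Section 4 is a quantitative form of Furstenberg's argument on invariant measures on projective space. Specialization and escape are used as in [EMO], and the adapted norms come from [RS].

We write $|g|$ for word length with respect to $S$.

## 2. The Hellinger inequality

Here is the principle of [DN] in the form we need.

**Lemma 2.1.** *Suppose $\Gamma=\langle S\rangle$ acts on a measure space $X$, preserving the measure, and $X=\bigsqcup_{\gamma\in\Gamma}\gamma\Omega$ up to a null set. If $F\ge0$ and $\|F\|_2=1$, then*
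$$\delta(S)\le\max_{s\in S}\|F\circ s-F\|_2 .$$

Up to a factor $\sqrt2$, the norms on the right are the Hellinger distances between the probability measure with density $F^2$ and its translates.

*Proof.* Put $\nu(\gamma)=\int_{\gamma\Omega}F^2$. By Cauchy–Schwarz,
$$|\nu(sA)-\nu(A)|\le\tfrac12\|(F\circ s)^2-F^2\|_1\le\|F\circ s-F\|_2.\qquad\square$$

**Lemma 2.2.**

1. *If $\langle S\rangle<\operatorname{Isom}(\mathbb H^n)$ is discrete, then $\delta(S)\le\sqrt n\,\max_{s\in S}\operatorname{dist}(x,sx)$ for every $x$.*
2. *If $\langle S\rangle<\mathrm{GL}_d(\mathbb C)$ is discrete, then $\delta(S)\le\max_{s\in S}\|s\|^{3d^2}-1$.*

*Proof.* (1) Use the hyperboloid $x_0^2-x_1^2-\dots-x_n^2=1$, $x_0>0$, with base point $x=(1,0,\dots,0)$. The function $F=x_0^{-n}$ is square integrable and invariant under the stabilizer of $x$. Its derivative along the boost in the $(x_0,x_1)$-plane is $F'=-nx_1x_0^{-n-1}$. By symmetry,
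$$\|F'\|_2^2=n\int(x_1^2+\dots+x_n^2)\,x_0^{-2n-2}\le n\|F\|_2^2 .$$
Up to multiplication on both sides by elements fixing $x$, an isometry $s$ is this boost at time $\operatorname{dist}(x,sx)$. Hence $\|F\circ s-F\|_2\le\sqrt n\operatorname{dist}(x,sx)\|F\|_2$. Apply Lemma 2.1.

(2) Put $M(g)=\max(\|g\|,\|g^{-1}\|)$. Haar measure is $|\det g|^{-2d}dg$, so $\{M\le R\}$ has measure $O_d(R^{4d^2})$. Thus $F=M^{-3d^2}$ is square integrable. If $R=\max_s\|s\|$, then $R^{-1}\le M(sg)/M(g)\le R$. So $|F\circ s-F|\le(R^{3d^2}-1)F$, and Lemma 2.1 applies. $\square$

## 3. A polynomial height gap

Let $K$ be a number field, with absolute values $|\cdot|_v$ extending the usual ones on $\mathbb Q$. For a function $f$ on the places of $K$, write
$$\int f=\sum_v\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}\,f(v).$$
The archimedean places have total mass $1$. The product formula says that $\int\log|z|_v=0$ for $z\in K^\times$. The Weil height is $\operatorname{ht}(z)=\int\log^+|z|_v$, and $\operatorname{ht}(z)=\operatorname{ht}(1/z)$.

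For a finite symmetric set $S\subset\mathrm{GL}_d(K)$, put
$$\rho_v(S)=\inf_{L\ge1}\max_{w\in S^L}\|w\|_v^{1/L},\qquad \hat h(S)=\int\log\rho_v(S).$$
The infimum is also the limit. It is at least $1$ and does not depend on the choice of operator norm. The height is unchanged when $K$ is enlarged.

Call a family $(r_v)$ *admissible* for $S$ if:

- $r_v>\log\rho_v(S)$ on a finite set of places, containing the archimedean places and those where $S$ is not integral;
- $r_v=0$ at all other places.

Then $\hat h(S)$ is the infimum of $\int r_v$ over admissible families. Every eigenvalue $\lambda$ of $g\in\langle S\rangle$ satisfies $|\lambda|_v^{\pm1}\le e^{r_v|g|}$.

### 3.1. Two estimates

The first is a standard kind of Vandermonde estimate; compare [MW].

**Lemma 3.1.** *Let $k\ge2$ and $\alpha\in K^\times$, with $\alpha^j\ne1$ for $1\le j<k$. Put $\kappa_v=k$ at archimedean places and $\kappa_v=1$ elsewhere. Then*
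$$\int\log^+\frac1{\kappa_v|1-\alpha|_v}\le\frac{2\log k}{k}+4k\operatorname{ht}(\alpha).$$

*Proof.* Let $\Delta=\det(\alpha^{ij})_{0\le i,j<k}=\prod_{i<j}(\alpha^j-\alpha^i)\neq0$ and $A_v=\max(1,|\alpha|_v)$. Hadamard's inequality and the ultrametric inequality give $|\Delta|_v\le\kappa_v^{k/2}A_v^{k^3}$. Also $|\alpha^j-\alpha^i|_v\le\kappa_v|1-\alpha|_vA_v^k$. Using the better of the two resulting bounds,
$$\log|\Delta|_v\le\frac k2\log\kappa_v+k^3\log A_v-\binom k2\log^+\frac1{\kappa_v|1-\alpha|_v}.$$
Integrate and use the product formula. $\square$

**Lemma 3.2.** *Let $P$ be an idempotent of rank $p$, with $0<p<d$, commuting with an invertible matrix $a$. Let $\lambda$ and $\mu$ run, with multiplicity, over the eigenvalues of $a$ on $\operatorname{im}P$ and $\ker P$ respectively. Assume that $\lambda\ne\mu$ always, and that $\|a^{\pm1}\|\le R$. For an ultrametric norm,*
$$\|P\|\le\prod_{\lambda,\mu}\frac{R^2}{|1-\lambda/\mu|}.$$
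*For a Hermitian norm,*
$$\|P\|^2\le\prod_{\lambda,\mu}\left(1+\frac{(R^2-R^{-2})^2}{|1-\lambda/\mu|^2}\right).$$

*Proof.* Suppose $B$ vanishes on $\ker P$ and restricts to an automorphism $B_1$ of $\operatorname{im}P$. Then $P=B_1^{-1}B$. We have $\|B_1^{-1}\|\le\|B_1\|^{p-1}/|\det B_1|$, by Cayley–Hamilton in the ultrametric case and by singular values in the Hermitian case. Hence
$$\|P\|\le\|B\|^p/|\det B_1|.$$
All eigenvalues of $a$ have absolute value in $[R^{-1},R]$.

In the ultrametric case take $B=\prod_\mu(a-\mu)$. Then $\|B\|\le R^{d-p}$ and $\det B_1=\prod(\lambda-\mu)$, which gives the claim.

In the Hermitian case we may assume $\|a\|<R$, by continuity in $R$. Put $T=a/R$, $\lambda'=\lambda/R$ and $\mu'=\mu/R$, and take
$$B=\prod_\mu(T-\mu')(1-\overline{\mu'}T)^{-1}.$$
Each factor is a contraction, because
$$\|(1-\overline{\mu'}T)x\|^2-\|(T-\mu')x\|^2=(1-|\mu'|^2)(\|x\|^2-\|Tx\|^2)\ge0.$$
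Therefore
$$\|P\|^2\le\prod\frac{|1-\overline{\mu'}\lambda'|^2}{|\lambda'-\mu'|^2}=\prod\left(1+\frac{(1-|\lambda'|^2)(1-|\mu'|^2)}{|\mu'|^2\,|1-\lambda/\mu|^2}\right).$$
Now use $|\lambda'|,|\mu'|\ge R^{-2}$. $\square$

### 3.2. The gap

For $N\ge1$ put $k(N)=\lceil C_0N\log 2N\rceil$. Here $C_0$ is a large absolute constant, chosen so that $k=k(N)$ satisfies $k\ge2$ and
$$2N(\log k)/k\le1/200.$$
In the notation of Lemma 3.2, call $P$ *$N$-separated for $a$* if $p(d-p)\le N$ and $(\lambda/\mu)^j\ne1$ for all $\lambda,\mu$ and all $1\le j<k(N)$.

**Proposition 3.3.** *Let $S\subset\mathrm{GL}_d(\overline{\mathbb Q})$ be finite and symmetric. Let $a\in S$ and $g\in\langle S\rangle$, with $|g|\le\ell$ and $\ell\ge1$. Then $\hat h(S)\ge c\beta$ in each of the following cases.*

*(i) There are $N$-separated idempotents $P,P'$ for $a$ with $\operatorname{tr}\big([P,gP'g^{-1}]^2\big)\ne0$, where $[P,Q]=PQ-QP$. Here $\beta=1/(\ell dN^3\log^22N)$.*

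*(ii) $a=\lambda(1+X)$ with $\lambda$ a scalar, $X$ nilpotent and $\operatorname{tr}(Xg)\ne0$. Here $\beta=1/(\ell d^5)$.*

*Proof.* Put $b=gag^{-1}$ in case (i) and $b=g$ in case (ii). The set $S'=\{a^{\pm1},b^{\pm1}\}$ satisfies $\hat h(S')\le3\ell\,\hat h(S)$. Take $K$ to contain all entries and eigenvalues used below. Let $(r_v)$ be admissible for $S'$ and put $H=\int r_v$. It suffices to prove $H\ge c\ell\beta$.

**Norms.** At a finite place, use the ultrametric norm $\|x\|=\sup_we^{-r_v|w|}\|wx\|_{\max}$, where $w$ ranges over words in $S'$. Then $\|s\|\le e^{r_v}$ for $s\in S'$.

At an archimedean place, put $\theta=e^{2r_v}$ and use the Hermitian norm
$$\|x\|^2=\sum_{t\ge0}\theta^{-t}\,\mathbb E\,\|w_tx\|_{\rm Eucl}^2,$$
where $w_t$ is a product of $t$ independent uniform choices from $a,a^{-1},b,b^{-1}$. The series converges. Summing over these four matrices, we have $\sum_s\|sx\|^2\le4\theta\|x\|^2$. So $R=\max_s\|s\|$ satisfies $1\le R^2\le4\theta$.

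Summing the same inequality over an orthonormal basis gives
$$\sum_\sigma(\sigma-\sigma^{-1})^2\le4d(\theta-1),$$
where $\sigma$ runs over the $2d$ singular values of $a$ and $b$. Hence $(R-R^{-1})^2\le8dr_v\theta$. Since $(R+R^{-1})^2\le7\theta$, we obtain
$$(R^2-R^{-2})^2\le56\,d\,r_v\,e^{4r_v}.\tag{3.1}$$

**Case (i).** Put $k=k(N)$ and $Q=gP'g^{-1}$. Then $Q$ is $N$-separated for $b$. Combine Lemma 3.2 with (3.1) and the inequality
$$1+t^2/u^2\le(1+k^2t^2)\max\big(1,(ku)^{-2}\big).$$
At every place this gives
$$0\le\log\|P\|_v\le30Nk^2d\,r_v+\sum_{\lambda,\mu}\log^+\frac1{\kappa_v|1-\lambda/\mu|_v}.$$
Since $\operatorname{ht}(\lambda/\mu)\le2H$, Lemma 3.1 yields
$$\int\log\|P\|_v\le\omega,\qquad\text{where }\ \omega=\frac1{200}+40Nk^2dH.\tag{3.2}$$
The same bound holds for $Q$.

By hypothesis, $[P,Q]$ has an eigenvalue $z\ne0$. At finite places, $|z|_v\le\|P\|_v\|Q\|_v$. At archimedean places, the identity $4[P,Q]=[2P-1,2Q-1]$ gives
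$$|z|_v\le\tfrac12\|2P-1\|_v\,\|2Q-1\|_v.$$
In a suitable orthonormal basis, $P=\left(\begin{smallmatrix}1&Y\\0&0\end{smallmatrix}\right)$, and $\|P\|^2=1+\|Y\|^2$. With $t=\log\|P\|$, it follows that
$$\|2P-1\|\le1+2\sqrt{e^{2t}-1}\le e^{t+3\sqrt t}.$$
The same holds for $Q$. The product formula, (3.2), and Cauchy–Schwarz over the archimedean places now give
$$0=\int\log|z|_v\le-\log2+2\omega+6\sqrt\omega .$$
This forces $\omega>1/100$. So $H\ge1/(8000Nk^2d)$, as required.

**Case (ii).** Put $z=\operatorname{tr}(Xb)\neq0$. At finite places, $|z|_v\le e^{3r_v}$. At archimedean places, $\operatorname{tr}X=0$ gives the Hilbert–Schmidt bound
$$\|X\|_{\rm HS}^2=\|a/\lambda\|_{\rm HS}^2-d\le d(R^4-1).$$
So $|z|_v^2\le d^2R^4(R^2-R^{-2})$, and (3.1) gives $|z|_v^4\le Cd^5r_ve^{12r_v}$. By the product formula and Jensen's inequality,
$$0\le\log(Cd^5H)+12H.$$
Hence $H\ge cd^{-5}$. $\square$

## 4. Almost invariant measures force small height

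Let $d\ge2$, let $V$ be the standard representation of $\mathrm{GL}_d$, and let $\operatorname{Sym}^2V\subset V\otimes V$ be the space of symmetric tensors. Say that $\Gamma<\mathrm{GL}_d$ satisfies $(*)$ if:

- its elements have determinant $\pm1$, and $V$ is absolutely irreducible;
- there is an absolutely irreducible submodule $W\subset\operatorname{Sym}^2V$ containing $y\otimes y$ for some $y\ne0$;
- either $W=\operatorname{Sym}^2V$, or $d\ge3$ and $\Gamma$ acts trivially on $\operatorname{Sym}^2V/W$.

This holds if the Zariski closure of $\Gamma$ is $\mathrm{SL}_d$ or $\mathrm{Sp}_d$, with $W=\operatorname{Sym}^2V$. It also holds if the closure is $\mathrm{SO}_d$ or $\mathrm O_d$ with $d\ge3$: take $W$ to be the traceless tensors and $y$ isotropic. We call these four families of groups *classical*.

**Proposition 4.1.** *If $S\subset\mathrm{GL}_d(\overline{\mathbb Q})$ is finite and symmetric and $\Gamma=\langle S\rangle$ satisfies $(*)$, then*
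$$\delta(S)\ge c\min\left(d^{-10},\ \frac{\hat h(S)}{d^6\log d}\right).$$

*Proof.* Let $S,W,y$ be defined over a number field $K$. Let $(r_v)$ be admissible for $S$ and put $H=\int r_v$. At a place $v$ we work over an algebraic closure of $K_v$.

**Step 1: coordinates.** At each $v$ there is a basis of $V$ in which all entries of every $w\in\Gamma$ have absolute value at most $e^{r_v|w|}$.

- If $r_v=0$, take the standard basis.
- If $v$ is archimedean, take an Auerbach basis for the norm $\sup_we^{-r_v|w|}\|wx\|$. This is a basis of unit vectors whose coordinate functionals have norm one.
- Otherwise choose $t$ with $\rho_v(S)<|t|_v\le e^{r_v}$. The vectors $t^{-|w|}we_i$ generate a lattice over the valuation ring of $K_v(t)$. Take a basis of this lattice.

Use the corresponding maximum norms on $V$ and $V\otimes V$, and the dual norms on functionals.

**Step 2: quantitative irreducibility.** Let $E$ be $V$ or $W$. By Burnside's theorem, $\Gamma$ spans $\operatorname{End}(E)$, which has dimension at most $d^4$. The spans of the word balls increase strictly until they stabilize. So there is a set $T_E\subset\Gamma$ of elements of length at most $d^4$ that gives a basis of $\operatorname{End}(E)$. Then
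$$D_E=\det\big(\operatorname{tr}_E(hh')\big)_{h,h'\in T_E}\in K^\times.$$

Put $d_v=d$ at archimedean places and $d_v=1$ elsewhere. The entries of this matrix have absolute value at most $d_v^2e^{4d^4r_v}$. Hence all its minors, including $D_E$, have absolute value at most $d_v^{6d^4}e^{4d^8r_v}$. Define
$$B_v=d_v^{\,d^4}\,e^{d^8r_v}\prod_{z\in\{2,\,D_V,\,D_W\}}\max(1,|z|_v^{-1}).$$
Since $\operatorname{ht}(1/z)=\operatorname{ht}(z)$,
$$\int\log B_v\le C(d^8H+d^4\log d).\tag{4.1}$$

Write $X\lesssim Y$ for $X\le B_v^CY$, with $C$ absolute. Elements of $T_E$ and their inverses have norm $\lesssim1$. By Cramer's rule, every $Y\in\operatorname{End}(E)$ can be written as
$$Y=\sum_{h\in T_E}c_hh,\qquad |c_h|\lesssim\max_{h'\in T_E}|\operatorname{tr}_E(Yh')|.\tag{4.2}$$
Consequently, for any unit vectors $z,z'\in E$,
$$z'=\sum_{h\in T_E}c_h\,hz\qquad\text{with }|c_h|\lesssim1.\tag{4.3}$$
To see this, choose a coordinate functional $\phi$ with $|\phi(z)|=1$ and apply (4.2) to $Y(u)=\phi(u)z'/\phi(z)$.

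**Step 3: eigenvalues of short words.** Fix $\delta>\delta(S)$. Pushing a measure forward from $\Gamma$ gives a probability measure $\nu$ on the orbit $\Gamma y$ with $|\nu(gA)-\nu(A)|\le|g|\delta$ for all $g$ and $A$.

*Claim. If $d^2(|g|+d^4)\delta<1$, then every eigenvalue of $g$ has absolute value $\lesssim1$.*

Let $\lambda,\lambda'$ be eigenvalues of largest and smallest absolute value at $v$, and put $M=|\lambda/\lambda'|$. Since $\det g=\pm1$, it suffices to show $M\lesssim1$. We may assume $M>1$.

Choose functionals $\xi,\xi'$ of norm one with $\xi\circ g=\lambda\xi$ and $\xi'\circ g=\lambda'\xi'$. Let $\eta=\xi\otimes\xi'$, and let $\sigma$ be the norm of $\eta|_W$. We prove
$$1\lesssim\sigma\lesssim M^{-1/2}.$$

*Upper bound.* Let $A=\{x:|\xi(x)|<M^{-1/2}|\xi'(x)|\}$. Then
$$gA=\{x:|\xi(x)|<M^{1/2}|\xi'(x)|\}\supset A.$$
So the cone $Z=gA\setminus A$ has $\nu(Z)\le|g|\delta$. Moreover,
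$$|\eta(x\otimes x)|\le M^{-1/2}\|x\|^2\qquad\text{for }x\notin Z.$$

Among the functionals $\eta\circ h|_W$ with $h\in T_W$, choose a basis of their span whose determinant has maximal absolute value. It is indexed by a set $T'$ of at most $d^2$ elements. Each of the other functionals is a combination of these, with coefficients of absolute value at most $1$.

We have $\sum_{h\in T'}\nu(h^{-1}Z)\le d^2(|g|+d^4)\delta<1$. So some $x\in\Gamma y$ satisfies $hx\notin Z$ for all $h\in T'$. Rescale $x$ to a unit vector. Then $z=x\otimes x$ is a unit vector in $W$. The bound $|\eta(hz)|\lesssim M^{-1/2}$ holds for $h\in T'$, and therefore for all $h\in T_W$. By (4.3), $\sigma\lesssim M^{-1/2}$.

*Lower bound.* Let $\xi,\xi'$ attain their norms at unit vectors $x_1,x_2$. For some $x\in\{x_1,x_2,x_1+x_2\}$, the number $|\xi(x)\xi'(x)|$ is at least $1/4$ if $v$ is archimedean, and equals $1$ if $v$ is finite. Thus $\|x\|\lesssim1$ and $1\lesssim|\eta(x\otimes x)|$. If $W=\operatorname{Sym}^2V$, we are done.

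Otherwise $d\ge3$, so there is a unit vector $x_0\in\ker\xi\cap\ker\xi'$. By (4.3), write $x=\sum_{h\in T_V}c_h\,hx_0$ with $|c_h|\lesssim1$. Using the notation $u\cdot u'=\frac12(u\otimes u'+u'\otimes u)$, put
$$z=\sum_hc_h\,(h-1)(x_0\cdot h^{-1}x)=x\otimes x-\sum_hc_h\;x_0\cdot h^{-1}x .$$
Then $z\in W$, because $\Gamma$ acts trivially on $\operatorname{Sym}^2V/W$. Also $\|z\|\lesssim1$ and $\eta(z)=\eta(x\otimes x)$. Hence $1\lesssim\sigma$, and the claim follows.

**Step 4: summing over places.** Suppose $L\geq 1$ is an integer with $d^2(L+2d^4)\delta<1$. For $|w|\le L$ and $h\in T_V$, the claim gives $|\operatorname{tr}(wh)|\lesssim1$. By (4.2), $\|w\|\lesssim1$. Therefore
$$L\log\rho_v(S)\le C\log B_v.$$
Integrate, use (4.1), and let $H$ decrease to $\hat h(S)$:
$$L\,\hat h(S)\le C\big(d^8\hat h(S)+d^4\log d\big).$$
We may assume $\hat h(S)>0$. Then $L\le C\max\big(d^8,\ d^4\log d/\hat h(S)\big)$.

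If $\delta\le d^{-6}/8$, we can take $L=\lfloor1/(2d^2\delta)\rfloor\ge1/(4d^2\delta)$, which gives the stated lower bound for $\delta$. If $\delta>d^{-6}/8$, that bound holds trivially. Let $\delta$ decrease to $\delta(S)$. $\square$

**Corollary 4.2.** *Let $S\subset\mathrm{GL}_d(\mathbb C)$ be finite and symmetric, generating a group with classical Zariski closure. Suppose hypothesis (i) or (ii) of Proposition 3.3 holds over $\mathbb C$, with the corresponding $\beta$. Then*
$$\delta(S)\ge c\min\big(d^{-10},\ \beta/(d^6\log d)\big).$$

*Proof.* After conjugation, $W$ and $y$ are defined over $\overline{\mathbb Q}$. Define $D_V,D_W$ as above. Let $\mathcal A\subset\mathbb C$ be the $\overline{\mathbb Q}$-algebra generated by:

- the entries of the elements of $S$, and the eigenvalues of $a^{\pm1}$;
- the inverses of $D_V$, of $D_W$, and of the nonzero trace in the hypothesis;
- in case (i), the entries of $P,P'$ and the inverses of the finitely many numbers $(\lambda/\mu)^j-1$ in the definition of separation.

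By the Nullstellensatz there is a $\overline{\mathbb Q}$-algebra homomorphism $\mathcal A\to\overline{\mathbb Q}$. The image of $\langle S\rangle$ satisfies $(*)$, because $D_V$ and $D_W$ remain nonzero.

Hypothesis (i) or (ii) also persists. Indeed, nilpotence is a polynomial identity, and the rank of an idempotent is its trace. The identity $\det(t-aP)=t^{d-p}\prod(t-\lambda)$ specializes, as do its analogues for $1-P$, $P'$ and $1-P'$.

Since $\delta$ does not increase under homomorphisms, Propositions 3.3 and 4.1 give the result. $\square$

## 5. Hyperbolic manifolds

We use two standard facts about discrete groups [Rat]. First, two loxodromic elements with a common fixed point have the same axis. Second, a non-elementary group acts minimally on its limit set, and its finite-index subgroups have the same limit set.

We also use a theorem of Di Scala and Olmos [DO]: a connected Lie subgroup of $\mathrm{SO}(m,1)$ acting irreducibly on $\mathbb R^{m,1}$ equals $\mathrm{SO}_0(m,1)$.

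### Proof of Theorem A

Suppose $b\in\Gamma$ moves $x$ by at most $\varepsilon$ and does not preserve the axis of $a$. Put $S=\{a^{\pm1},b^{\pm1}\}$ and $\Gamma_0=\langle S\rangle<\mathrm O(n,1)$.

Let $e_\pm$ be future-pointing null vectors with $ae_\pm=\lambda^{\pm1}e_\pm$, where $\lambda>1$. The other eigenvalues of $a$ have modulus $1$. The lines through $e_+,e_-,be_+,be_-$ are distinct, and $\Gamma_0$ is non-elementary.

Let $V_{\mathbb R}$ be the span of the null lines in the limit set of $\Gamma_0$. It is an invariant Lorentzian subspace of some dimension $d$ with $3\le d\le n+1$. On it, the spectral projections of $a$ for $\lambda^{\pm1}$ are
$$P_\pm u=\frac{\langle u,e_\mp\rangle}{\langle e_+,e_-\rangle}\,e_\pm .$$

**The Zariski closure on $V_{\mathbb R}\otimes\mathbb C$ is classical.** Let $U\subset V_{\mathbb R}$ be a nonzero subspace invariant under a finite-index subgroup $\Gamma_1<\Gamma_0$. By minimality, each of the orbits $\Gamma_1e_\pm$ spans $V_{\mathbb R}$. So $U$ is not orthogonal to $e_-$, and some $u\in U$ has $P_+u\ne0$. Along powers $a^j\in\Gamma_1$ we have $\lambda^{-j}a^ju\to P_+u$. Thus $e_+\in U$, and $U=V_{\mathbb R}$.

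The real Zariski closure has finitely many components, so its identity component acts irreducibly. By [DO], the complex Zariski closure is $\mathrm{SO}_d$ or $\mathrm O_d$.

**Hypothesis (i) holds with $g=b$.** Both $P_+$ and $P_++P_-$ are $2d$-separated for $a$, since the relevant eigenvalue ratios have modulus different from $1$. Put $\tau_\pm=\operatorname{tr}(P_+\,bP_\pm b^{-1})$. Distinct future null directions have negative inner product, so
$$\tau_\pm=\frac{\langle be_\pm,e_-\rangle\,\langle e_+,be_\mp\rangle}{\langle e_+,e_-\rangle^2}>0 .$$
Take $P'=P_+$ if $\tau_+\ne1$, and $P'=P_++P_-$ otherwise. Then $\tau=\operatorname{tr}(P_+\,bP'b^{-1})$ is neither $0$ nor $1$. Since $P_+$ has rank one,
$$\operatorname{tr}\big([P_+,bP'b^{-1}]^2\big)=2\tau(\tau-1)\ne0 .$$

Apply Corollary 4.2, with $\ell=1$ and $N=2d$, to the restriction of $S$ to $V_{\mathbb R}\otimes\mathbb C$. Together with Lemma 2.2(1), this gives
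$$\frac{c}{n^{10}\log^3n}\le\delta(S)\le\sqrt n\,\varepsilon .$$
This is impossible if $\varepsilon\le cn^{-11}$ with $c$ small enough. So $\Gamma_\varepsilon(x)$ preserves the axis of $a$. A discrete group preserving a geodesic is virtually cyclic. $\square$

### Proof of Corollary B

(1) Every nontrivial element of $\Gamma$ is loxodromic, so Theorem A applies whenever $\Gamma_\varepsilon(x)$ is nontrivial.

(2) Let $\varepsilon=cn^{-11}$, and suppose every point is moved less than $\varepsilon$ by some nontrivial element. By Theorem A, the axis of such an element depends only on the point. It is locally constant, hence constant, and therefore $\Gamma$-invariant. This is impossible for a closed manifold.

So some ball of radius $\varepsilon/2$ embeds. Its volume is at least that of the Euclidean ball of the same radius, which contains a cube of side $\varepsilon/\sqrt n$.

(3) Let $\varepsilon\le c\min(n^{-11},1/m)$. By Theorem A, we need only treat a point $x$ moved at most $\varepsilon$ by a parabolic element $a$. Some power $u=a^j$ with $1\le j\le m$ is a pure translation of the horospheres at its fixed point.

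Suppose $b$ moves $x$ by at most $\varepsilon$ and does not fix that point. Then $u$ and $u'=bub^{-1}$ generate a non-elementary discrete group. The images of $u-1$ and $u'-1$ are two-dimensional and span an invariant Lorentzian subspace of dimension at most $4$. The group acts trivially on the orthogonal complement. So it acts discretely on a totally geodesic $\mathbb H^2$ or $\mathbb H^3$.

Both $u$ and $u'$ move the nearest-point projection of $x$ by at most $(m+2)\varepsilon$. For small $c$, this contradicts the Margulis lemma in dimensions $2$ and $3$. Hence $\Gamma_\varepsilon(x)$ lies in a cusp group and is virtually abelian.

Finally, cusp holonomy groups are finite subgroups of $\mathrm{GL}_{n-1}(\mathbb Z)$. Their elements have order at most $e^{C\sqrt{n\log n}}$ by [LN]. $\square$

## 6. Linear groups

**Lemma 6.1.** *Let $\Gamma=\langle S\rangle<\mathrm{GL}_d(\mathbb C)$ be strongly irreducible, and let $a\in S$.*

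1. *If $a$ has two eigenvalues whose ratio is not a root of unity, then hypothesis (i) of Proposition 3.3 holds with $\ell=d^4$ and $N=d^2$.*
2. *If $a$ is a scalar multiple of a nontrivial unipotent matrix, then hypothesis (ii) holds with $\ell=d^2$.*

*In both cases $\beta\ge c/(d^{11}\log^2d)$.*

*Proof.* Part (2) holds because words of length at most $d^2$ span the full matrix algebra.

For (1), let $P$ be the spectral projection of $a$ for one class of eigenvalues modulo roots of unity. It is $d^2$-separated. Put $f(g)=\operatorname{tr}([P,gPg^{-1}]^2)$.

The Zariski closure $G$ of $\Gamma$ is reductive. The semisimple part $a_s$ generates a diagonalizable algebraic subgroup $D<G$, whose maximal compact subgroup $D_c$ is Zariski dense in $D$. Choose a maximal compact subgroup $U<G$ containing $D_c$, and a $U$-invariant inner product. Since $P$ is a polynomial in $a_s$, it lies in the span of $D_c$, which is a commutative $*$-algebra. Hence $P$ is an orthogonal projection.

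Suppose $f$ vanishes on $\Gamma$. Then it vanishes on $U$, so each skew-Hermitian matrix $[P,uPu^{-1}]$ with $u\in U$ is zero. Distinct commuting orthogonal projections are at distance $1$. So the identity component of $U$ commutes with $P$, and so does its Zariski closure $G^0$. This contradicts strong irreducibility.

Finally, $f(g)$ is a linear function of $(gPg^{-1})^{\otimes2}$, which is an orbit point in a representation of dimension $d^4$. Words of length at most $d^4$ already span this orbit. So $f(g)\ne0$ for some $g$ with $|g|\le d^4$. $\square$

We use the fact that algebraic representations preserve neatness [Bo, §17]. In particular, the Zariski closure $G$ of a neat group is connected: apply this fact to a faithful representation of the finite group $G/G^0$.

### Proof of Theorem C

Case (1) follows from Lemma 6.1 and Proposition 3.3.

In case (2), some composition factor of $\overline{\mathbb Q}^{\,d}$ has dimension at least $2$. It is strongly irreducible, because the Zariski closure is connected. Some $a\in S$ is not scalar on it. By neatness, $a$ satisfies one of the two hypotheses of Lemma 6.1. Passing to a composition factor does not increase $\hat h$, so Proposition 3.3 gives the result. $\square$

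### Proof of Theorem D

(1) The Zariski closure of $\Gamma$ is connected and not solvable. So it maps onto an adjoint simple group $\overline G$ of rank at most $d$. The image $\overline S$ of $S$ generates a neat Zariski-dense subgroup.

Suppose first that $\overline G$ is exceptional. Then it embeds in $\mathrm{GL}_{248}$. By the uniform Tits alternative [Br2], two words in $\overline S$ of absolutely bounded length freely generate a free group. Hence $\delta(S)\ge c$.

Otherwise $\overline G$ is the quotient of $\mathrm{SL}_m$, $\mathrm{Sp}_m$ or $\mathrm{SO}_m$ by its finite centre, with $m\le2d+1$. Let $\widetilde S$ be the full preimage of $\overline S\cup\{1\}$. It generates a Zariski-dense, hence strongly irreducible, subgroup. Lifting measures uniformly along the fibres shows that $\delta(\widetilde S)\le\delta(S)$.

Let $a\in\widetilde S$ be non-central. If all ratios of its eigenvalues are roots of unity, then the image of $a_s$ in $\overline G$ has finite order, so it is trivial by neatness. In that case $a$ is a scalar multiple of a nontrivial unipotent matrix. Thus Lemma 6.1 always applies, and Corollary 4.2 gives
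$$\delta(S)\ge c/(d^{17}\log^3d).$$

(2) If the constant in the hypothesis is small enough, part (1) and Lemma 2.2(2) show that $\Gamma$ is solvable. By the Lie–Kolchin theorem, it is upper triangular in some basis. Its unipotent elements form a discrete normal subgroup $\Gamma_u$ with abelian quotient.

By Malcev's theory [Rag, Ch. II], the real span $\mathfrak u$ of $\log\Gamma_u$ is a Lie algebra, and $\log\Gamma_u$ generates an additive lattice in it. We have $\dim\mathfrak u\le d^2$, and $\operatorname{Ad}\Gamma$ preserves the lattice.

For $s\in S$, the eigenvalues of $\operatorname{Ad}s$ on $\mathfrak u$ are therefore nonzero algebraic integers of degree at most $d^2$, all of whose conjugates have modulus at most $(1+cd^{-20})^2$. Dobrowolski [Do] proved that a nonzero algebraic integer of degree $D$ that is not a root of unity has a conjugate of modulus at least $1+c'D^{-2}$, with $c'>0$ absolute. So, for small $c$, these eigenvalues are roots of unity.

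The group $\Gamma$ acts triangularly on $\mathfrak u\otimes\mathbb C$. Its diagonal characters are among the ratios $\gamma_{ii}/\gamma_{jj}$ and their complex conjugates. By neatness, those that occur are trivial on $S$, and hence on $\Gamma$.

So there is a flag $\mathfrak u=\mathfrak u_0\supset\mathfrak u_1\supset\dots\supset0$ with $(\operatorname{Ad}\gamma-1)\mathfrak u_i\subset\mathfrak u_{i+1}$ for all $\gamma\in\Gamma$. Taking logarithms for $\gamma\in\Gamma_u$ gives $[\mathfrak u,\mathfrak u_i]\subset\mathfrak u_{i+1}$. Thus $\Gamma$, followed by the groups $\Gamma\cap\exp\mathfrak u_i$, is a central series, and $\Gamma$ is nilpotent. $\square$

## References

[BGS] W. Ballmann, M. Gromov, V. Schroeder, *Manifolds of Nonpositive Curvature*, Birkhäuser, 1985.

[Be] M. Belolipetsky, Hyperbolic orbifolds of small volume, *Proceedings of the ICM, Seoul 2014*; arXiv:1402.5394.

[Bo] A. Borel, *Introduction aux groupes arithmétiques*, Hermann, 1969.

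[Br1] E. Breuillard, A height gap theorem for finite subsets of $\mathrm{GL}_d(\overline{\mathbb Q})$ and nonamenable subgroups, *Ann. of Math.* 174 (2011).

[Br2] E. Breuillard, A strong Tits alternative, arXiv:0804.1395, Theorem 1.1.

[BK] P. Buser, H. Karcher, *Gromov's Almost Flat Manifolds*, Astérisque 81 (1981).

[CHL] L. Chen, S. Hurtado, H. Lee, A height gap in $\mathrm{GL}_d(\overline{\mathbb Q})$ and almost laws, arXiv:2110.15404.

[DO] A. J. Di Scala, C. Olmos, The geometry of homogeneous submanifolds of hyperbolic space, *Math. Z.* 237 (2001).

[Do] E. Dobrowolski, On the maximal modulus of conjugates of an algebraic integer, *Bull. Acad. Polon. Sci.* 26 (1978).

[DN] R. G. Douglas, P. W. Nowak, Hilbert $C^*$-modules and amenable actions, arXiv preprint, 2009.

[EMO] A. Eskin, S. Mozes, H. Oh, On uniform exponential growth for linear groups, *Invent. Math.* 160 (2005).

[FH] S. Friedland, S. Hersonsky, Jørgensen's inequality for discrete groups in normed algebras, *Duke Math. J.* 69 (1993).

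[Ge] M. Gendulphe, Systole et rayon maximal des variétés hyperboliques non compactes, arXiv:1107.5975.

[Ke] R. Kellerhals, On the structure of hyperbolic manifolds, *Israel J. Math.* 143 (2004).

[LN] G. Levitt, J.-L. Nicolas, On the maximum order of torsion elements in $\mathrm{GL}(n,\mathbb Z)$ and $\mathrm{Aut}(F_n)$, *J. Algebra* 208 (1998).

[Ma] G. J. Martin, Balls in hyperbolic manifolds, *J. London Math. Soc.* 40 (1989).

[MW] M. Mignotte, M. Waldschmidt, On algebraic numbers of small height: linear forms in one logarithm, *J. Number Theory* 47 (1994).

[Rag] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[Rat] J. G. Ratcliffe, *Foundations of Hyperbolic Manifolds*, Springer, Graduate Texts in Mathematics 149.

[RS] G.-C. Rota, G. Strang, A note on the joint spectral radius, *Indag. Math.* 22 (1960).
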